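# The Bogomolov multiplier and the evenness conjectures for classifying spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the $p$-primary Bogomolov multiplier of a compact Lie group $G$ injects into the torsion of the Morava $E$-theory of $BG$ at every height $n\ge 2$. This has three consequences. The Hopkins–Kuhn–Ravenel evenness conjecture is false at the prime $2$, and the smallest counterexamples have order $64$. The Kono–Yagita conjecture that $BP^{\rm odd}(BG)=0$ is false at every prime, even for connected groups. Geometric equivariant unitary bordism can be nonzero in odd degrees.

## 1. Introduction

Fix a prime $p$. For a finite group $G$, the character map of Hopkins, Kuhn and Ravenel [HKR] describes $E_n^0(BG)$ modulo torsion. Barthel and Stapleton [BS2] used it to compute the total power operation, again modulo torsion. Nothing is lost when $K(n)^*(BG)$ is concentrated in even degrees, since $E_n^*(BG)$ is then free. We exhibit a general source of the torsion that characters miss, and use it to settle the following three problems.

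### Previous results

**1. Morava $K$-theory.** Hopkins, Kuhn and Ravenel conjectured that $K(n)^{\rm odd}(BG)=0$ for every finite group $G$. Kriz [Kr] and Kriz–Lee [KrL] disproved this for odd $p$, using the Sylow subgroup of $GL_4(\mathbb F_p)$, of order $p^6$. At $p=2$, Schuster [Sch] proved the conjecture for groups of order $32$, and to our knowledge no counterexample was known.

**2. Brown–Peterson cohomology.** Kono and Yagita [KY, Conjecture 4(1)] conjectured that $BP^{\rm odd}(BG)=0$ for every compact Lie group $G$, and verified this in a number of cases. Kameko [Ka] discusses this conjecture and disproves a companion conjecture about Milnor operations. We know of no earlier connected group $G$ for which $BG$ has odd Brown–Peterson cohomology or odd Morava $K$-theory.

**3. Equivariant bordism.** The geometric unitary bordism groups $\Omega^{U,G}_*$ were conjectured to be free over $MU_*$ on even generators. Samperton [Sam] and Ángel–Samperton–Segovia–Uribe [ASSU] found torsion in degree $2$. S. Kriz [SKr] found odd classes in the homotopical theory. Whether the geometric groups can be nonzero in odd degrees is recorded as open in [SS].

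### New results

For a compact Lie group $G$, the group $H^3(BG;\mathbb Z)$ is finite. Put
$$B_0(G)=\ker\Big(H^3(BG;\mathbb Z)\to\prod_{H\subset G\text{ closed abelian}}H^3(BH;\mathbb Z)\Big).$$
For finite $G$ this is the Bogomolov multiplier [Bo].

**Theorem A.** *For every compact Lie group $G$ and every $n\ge2$ there is a natural injection of pointed sets*
$$y\colon H^3(BG;\mathbb Z)_{(p)}\longrightarrow E_n^{2p+2}(BG)\cong E_n^0(BG).$$
*It sends $B_0(G)_{(p)}$ into the torsion subgroup, which for finite $G$ is the kernel of the character map.*

**Theorem B.** *Let $G$ be a compact Lie group and $A\subset G$ a finite abelian $p$-subgroup generated by $r\ge0$ elements. Suppose that $B_0(C_G(A))$ has an element of order $p$. Then, for all $n\ge r+2$:*

1. *$E_n^0(BG)$, $BP^{\rm even}(BG)$ and $MU^{\rm even}(BG)$ have elements of order $p$;*
2. *$K(n)^{\rm odd}(BG)\ne0$;*
3. *$E_n^{\rm odd}$, $BP^{\rm odd}$ and $MU^{\rm odd}$ are nonzero on $B(G\times G)$.*

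**Corollary C.** *The conclusions of Theorem B hold in the following cases.*

| | Group | Prime | Heights |
|---|---|---|---|
| (a) | $C_8\rtimes Q_8$, of order $64$, with $Q_8$ acting through a surjection onto $\operatorname{Aut}(C_8)$ | $2$ | $n\ge2$ |
| (b) | a suitable group of order $p^5$ | odd | $n\ge2$ |
| (c) | $PU(N)$ with $p^3\mid N$ | any | $n\ge5$ |
| (d) | $GL_N(\mathbb F_p)$ with $N\ge20$ | any | $n\ge7$ |

Case (a) disproves the Hopkins–Kuhn–Ravenel conjecture at $p=2$. The order $64$ is minimal: by [Sch] and transfer, a finite group whose Sylow $2$-subgroup has order at most $32$ has even Morava $K$-theory. By case (c), the connected group $PU(p^3)\times PU(p^3)$ disproves the Kono–Yagita conjecture. Case (d) includes the simple groups $GL_N(\mathbb F_2)$.

**Theorem D.** *Let $G$ be a finite group with $K(2)^{\rm odd}(BG)\neq 0$. For some power $\Gamma=G^k$ there is a closed odd-dimensional unitary manifold with a free $\Gamma$-action that bounds no compact unitary $\Gamma$-manifold. In particular, for every $p$ there is a finite $p$-group $\Gamma$ with $\Omega^{U,\Gamma}_{\rm odd}\ne0$.*

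The Bogomolov multiplier has been used before to produce counterexamples for Chow rings [To] and for equivariant bordism of surfaces [Sam, ASSU]. The class $y$ is Tamanoi's $BP$ fundamental class [Ta]. Our starting point is that it defines an injective operation on $BG$, because $KU^1(BG)=0$. The counterexample to the Hopkins–Kuhn–Ravenel conjecture needs only Sections 2, 3 and 7(a).

## 2. Conventions and quoted results

We take $E_n^*=W(\mathbb F_{p^n})[[u_1,\dots,u_{n-1}]][u^{\pm1}]$ with its standard $BP$-orientation, and write $I_m=(p,u_1,\dots,u_{m-1})\subset E_n^0$. Euler classes $e(\lambda)$ of characters are normalized to lie in degree $0$. Put $\ell=BP\langle1\rangle$ and $E(n)=v_n^{-1}BP\langle n\rangle$. We use the following results.

**(L)** [La] For a finite complex $Y$, $BP^*(Y)$ is a finitely presented $BP_*BP$-comodule. Such comodules form an abelian category. Each has a finite filtration whose quotients are shifts of $BP^*/(p,v_1,\dots,v_{j-1})$ with $0\le j<\infty$. For $h=E(n)$ or $E_n$, the functor $h^*\otimes_{BP^*}-$ is exact on this category, and $h^*(Y)=h^*\otimes_{BP^*}BP^*(Y)$.

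**(Q)** [Q] For a finite complex $Y$, the $BP^*$-module $BP^*(Y)$ is generated in nonnegative degrees.

**(W)** [Wi, BW] For every CW complex $X$, the map $BP^j(X)\to BP\langle m\rangle^j(X)$ is onto when $j\le2(1+p+\dots+p^m)$.

**(HS)** [HS, §§2 and 8] If $K(n)^{\rm odd}(X)=0$, then $E_n^*(X)$ is even and pro-free, hence torsion-free.

A tower $\{M_k\}$ is *pro-zero* if for each $k$ some transition map $M_l\to M_k$ vanishes. If $X$ is an increasing union of finite subcomplexes $X_k$, then $E_n^*(X)=\lim E_n^*(X_k)$, because the groups $E_n^j(X_k)$ are compact.

To treat odd classes and torsion together, let $\Phi$ denote either of the following functors on graded abelian groups:
$$\Phi_1M=M^{\rm odd},\qquad \Phi_2M=\{x\in M^{\rm even}:px=0\}.$$
Both commute with inverse limits, with flat base change of evenly graded rings, and with the exact functors in (L).

**Lemma 2.1.** *Let $G$ be a compact Lie group, and give $BG$ a CW structure with finite skeleta $X_k$. Let $h$ be $KU$, $MU$ or $BP$. If $\Phi h^*(BG)=0$, then the tower $\{\Phi h^*(X_k)\}$ is pro-zero in each degree.*

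*Proof.* Let $j$ be odd. Since $H^{\rm odd}(BG;\mathbb Q)=0$, the map $h^j(X_{k+1})\to h^j(X_k)$ is rationally zero, so it has finite image. Thus $\{h^j(X_k)\}$ is pro-isomorphic to a tower of finite groups, and its $\lim^1$ vanishes. For $j$ even, the groups $h^j(X_k)[p]$ are finite.

In both cases the Milnor sequence shows that $\Phi h^*(BG)\to\lim\Phi h^*(X_k)$ is onto. A tower of finite groups with zero limit is pro-zero. ∎

## 3. Proof of Theorem A

The first lemma is a known consequence of (W); compare [JW].

**Lemma 3.1.** *Let $Y$ be a finite complex, $n\ge1$ and $j<2(1+p+\dots+p^n)$. Then both maps $BP\langle n\rangle^j(Y)\to E(n)^j(Y)\to E_n^j(Y)$ are injective.*

*Proof.* Put $i=j-2p^n+1$, so that $i\le2(1+\dots+p^{n-1})$. In the exact sequence
$$BP\langle n\rangle^{i}(Y)\to BP\langle n-1\rangle^{i}(Y)\to BP\langle n\rangle^{j}(Y)\xrightarrow{v_n}BP\langle n\rangle^{i+1}(Y),$$
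the first map is onto by (W). So $v_n$ is injective in degree $j$. Since $v_n$ lowers degree, all its powers are injective as well. This handles the first map.

For the second, use the filtration in (L). The map $E(n)^*\otimes M\to E_n^*\otimes M$ is injective when $M=BP^*/(p,\dots,v_{t-1})$. By exactness it is injective for every finitely presented comodule $M$. ∎

**Lemma 3.2.** *Let $G\subset U(d)$ be closed. If $x\in E_n^*(BG)$ restricts to zero on all closed abelian subgroups, then $d!\,x=0$.*

*Proof.* For a compact Lie group $K$ and a finite $K$-CW complex $F$, let $[F]_K\in E_n^0(BK)$ be the image of its equivariant Euler characteristic [LMS, Chapters IV and V]. This class is compatible with restriction and is the alternating sum of the classes of the equivariant cells. Moreover $[K/H]_K=\operatorname{tr}_H^K(1)$, where $\operatorname{tr}$ is the Becker–Gottlieb transfer.

Let $T\subset U(d)$ be the diagonal torus and $F=U(d)/T$. For a proper closed subgroup $H\subset T$, the orbit $T/H$ has a nowhere vanishing invariant vector field, so $[T/H]_T=0$. Hence $[F]_T=\chi(F^T)=d!$. Restriction from $E_n^0(BU(d))$ to $E_n^0(BT)$ is injective. Therefore $[F]_{U(d)}=d!$, and so $[F]_G=d!$.

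The isotropy groups of $G$ on $F$ are abelian. Thus $d!=\sum_i\pm\operatorname{tr}_{H_i}^G(1)$ with each $H_i$ abelian, and
$$d!\,x=\sum_i\pm\operatorname{tr}_{H_i}^G(x|_{H_i})=0.\qquad∎$$

*Proof of Theorem A.* The cofibre sequence $\Sigma^{2p-2}\ell\to\ell\to H\mathbb Z_{(p)}$ gives exact sequences
$$\ell^3(X)\to H^3(X;\mathbb Z_{(p)})\xrightarrow{\ \delta\ }\ell^{2p+2}(X).$$
Let $\iota$ be the fundamental class of $K(\mathbb Z,3)$. By (W) with $m=1$, the class $\delta\iota$ lifts to some $y\in BP^{2p+2}(K(\mathbb Z,3))$. For $\alpha\colon BG\to K(\mathbb Z,3)$ put $y(\alpha)=\alpha^*y$, and use the same name for its image in $E_n$-cohomology. This construction is natural, and $y(0)=0$.

By Atiyah–Segal [AS], $KU^{\rm odd}(BG)=0$. By Lemma 3.1, $\ell^3(X_k)$ embeds naturally in $E(1)^3(X_k)$, which is a summand of $KU^3(X_k)_{(p)}$. So Lemma 2.1 provides $k\ge4$ such that $\ell^3(X_k)\to\ell^3(X_4)$ is zero.

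Let $\alpha\ne\alpha'$ lie in the $p$-primary part of $H^3(BG;\mathbb Z)$. Their difference is nonzero in $H^3(X_4;\mathbb Z_{(p)})$, so its restriction to $X_k$ does not lift to $\ell^3(X_k)$. Therefore $\delta\alpha\ne\delta\alpha'$ in $\ell^{2p+2}(X_k)$.

It follows that $y(\alpha)$ and $y(\alpha')$ have different images in $BP\langle n\rangle^{2p+2}(X_k)$. Since $n\ge2$, Lemma 3.1 shows that they have different images in $E_n^{2p+2}(X_k)$. This proves injectivity.

If $\alpha\in B_0(G)$, then by naturality $y(\alpha)$ vanishes on all closed abelian subgroups. It is torsion by Lemma 3.2. ∎

Together with (HS), this already shows that $B_0(G)_{(p)}\ne0$ implies $K(n)^{\rm odd}(BG)\ne0$ for all $n\ge2$.

## 4. Passing from a centralizer to the group

For finite groups, Barthel and Stapleton [BS1] showed that having even and free $E$-theory passes to centralizers, with a drop in height. We need a version for compact Lie groups that treats evenness and torsion separately.

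**Theorem 4.1.** *Let $A$ be a finite abelian $p$-subgroup of a compact Lie group $G$, generated by $r$ elements. Let $C=C_G(A)$ and $1\le m\le n-r$. If $\Phi E_n^*(BG)=0$, then $\Phi E_m^*(BC)=0$.*

*Proof.* Write $E=E_n$. Embed $G$ in $U(d)$ so that $A$ lies in the diagonal torus $T$. Put
$$R=E^0(BT)=E^0[[x_1,\dots,x_d]],\qquad E_T^*(W)=E^*(ET\times_TW).$$
Compact smooth $T$-manifolds are finite $T$-CW complexes. For any finite $T$-CW complex $W$, induction on cells shows that each $E_T^j(W)$ is a finitely generated $R$-module.

Let $X=U(d)/G$. Then $ET\times_TX$ is a flag bundle over $BG$, so
$$E_T^*(X)\cong E^*(BG)^{\oplus d!}.\tag{1}$$
In particular $\Phi E_T^*(X)=0$.

**Step 1: localization.** Let $L=C_{U(d)}(A)$, a product of unitary groups containing $T$, and let $Z=L/C\subset X^A$. The tangent space of $X^A$ at the base point is $(\mathfrak u(d)/\mathfrak g)^A=\mathfrak l/\mathfrak c$. So the compact connected orbit $Z$ is a connected component of $X^A$.

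Let $\mathcal S\subset R$ be the multiplicative set generated by the Euler classes of the characters of $T$ that are nontrivial on $A$. If a closed subgroup $H\subset T$ does not contain $A$, one of these characters is trivial on $H$, and so $\mathcal S^{-1}E_T^*(T/H)=0$. By induction on cells,
$$\mathcal S^{-1}E_T^*(X)\cong\mathcal S^{-1}E_T^*(X^A).$$
Put $M=E_T^*(Z)$. Since $M$ is a summand of $E_T^*(X^A)$, we obtain $\mathcal S^{-1}\Phi M=0$.

**Step 2: translation to the origin.** We claim that $(\Phi M)_{\mathfrak n}=0$, where $\mathfrak n=(I_m,x_1,\dots,x_d)\subset R$.

Let $\pi,\mu\colon A\times T\to T$ be the projection and the multiplication. Put
$$R_A=E^0(BA\times BT)=E^0(BA)\otimes_{E^0}R.$$
The ring $R_A$ is finite free over $R$ through $\pi^*$, and the Künneth theorem gives $E^*_{A\times T}(\pi^*Z)=R_A\otimes_{\pi^*}M$. The same statements hold for $\mu$, which differs from $\pi$ by an automorphism of $A\times T$. Since $A$ acts trivially on $Z$, the $(A\times T)$-spaces $\pi^*Z$ and $\mu^*Z$ coincide. Hence
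$$R_A\otimes_{\pi^*}\Phi M\cong R_A\otimes_{\mu^*}\Phi M\tag{2}$$
as $R_A$-modules.

Let $\mathbb K$ be an algebraic closure of the fraction field of $E^0/I_m$. Over $\mathbb K$, the $p$-divisible group $\mathbb G$ of $E$ has connected part of height $m$. So $\mathbb G(\mathbb K)\cong(\mathbb Q_p/\mathbb Z_p)^{n-m}$. Since $r\le n-m$, there is an injection of the character group $A^*$ into $\mathbb G(\mathbb K)$.

The ring $E^0(BA)$ represents $\operatorname{Hom}(A^*,\mathbb G)$; see [HKR, Proposition 5.12] and [St, §2]. Our injection is therefore an $E^0$-algebra map $\theta\colon E^0(BA)\to\mathbb K$ with $\theta(e(\lambda))\ne0$ for every nontrivial $\lambda\in A^*$. Extend $\theta$ to $R_A$ by sending each $x_i$ to $0$.

The map $\theta\mu^*$ sends $\mathcal S$ to units. By Step 1, the right side of (2) vanishes after base change along $\theta$, and so the left side does too. The kernel of $\theta\pi^*$ is $\mathfrak n$. Nakayama's lemma now proves the claim.

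**Step 3: finite approximations.** The closed manifolds $Y_k=(S^{2k-1})^d\times_TZ$ exhaust $Y=ET\times_TZ$. Put $J_k=(x_1^k,\dots,x_d^k)$. We claim that
$$\{M/J_kM\}\longrightarrow\{E^*(Y_k)\}\tag{3}$$
is a pro-isomorphism.

We follow [AS]. For a finite $T$-CW complex $W$, let $T$ act on $S^{2k-1}$ through its $i$th coordinate. The Gysin sequence gives
$$0\to E_T^*(W)/x_i^k\to E_T^*(W\times S^{2k-1})\to\ker\big(x_i^k\text{ on }E_T^{*+1}(W)\big)\to0.$$
The transition maps on the last term are multiplication by $x_i$. Since $E_T^*(W)$ is Noetherian, that tower is pro-zero. Apply this successively for $i=1,\dots,d$, with independent exponents $k_1,\dots,k_d$. Restricting to the cofinal diagonal gives the claim.

Next, the tower $\{\Phi(M_{\mathfrak n}/J_kM_{\mathfrak n})\}$ is pro-zero. For $\Phi_1$ it is zero by Step 2. For $\Phi_2$, Step 2 says that $P=M^0_{\mathfrak n}$ has no $p$-torsion. Given $k$, the Artin–Rees lemma provides $l$ with $pP\cap J_lP\subset pJ_kP$. Then $pa\in J_lP$ implies $a\in J_kP$, as required.

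The $x_i$ act nilpotently on the terms of (3), so localizing those terms at $\mathfrak n$ is the same as localizing them at $I_m\subset E^0$. We conclude that $\{\Phi E^*(Y_k)_{I_m}\}$ is pro-zero.

**Step 4: change of height.** Given $k$, choose $l$ so that $\Phi E^*(Y_l)_{I_m}\to\Phi E^*(Y_k)_{I_m}$ is zero. Let $Q$ be the image of $\Phi BP^*(Y_l)\to\Phi BP^*(Y_k)$. By (L), $Q$ is a finitely presented comodule and $(E^*\otimes_{BP^*}Q)_{I_m}=0$.

For $j\le m$ we have $(E^0/I_j)_{I_m}\ne0$. So every quotient $BP^*/(p,\dots,v_{j-1})$ in a Landweber filtration of $Q$ has $j>m$. Since $v_m$ is a unit in $E_m^*$, it follows that $E_m^*\otimes_{BP^*}Q=0$.

Thus $\{\Phi E_m^*(Y_k)\}$ is pro-zero, and $\Phi E_m^*(Y)=0$. Finally, $Y\to BC$ is an iterated projective bundle with fibre $L/T$. Hence $E_m^*(BC)$ injects into $E_m^*(Y)$. ∎

## 5. Torsion produces odd classes on the square

**Proposition 5.1.** *Let $G$ be a compact Lie group. If $E_2^0(BG)$ has an element of order $p$, then $E_2^{\rm odd}(BG\times BG)\ne0$.*

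*Proof.* Write $E=E_2$, and keep the notation $T,R,X$ of Section 4. Suppose that $E^{\rm odd}(BG\times BG)=0$. Then $E^{\rm odd}(BG)=0$, since $BG$ is a retract of its square. By (1), both $E_T^*(X)$ and $E^*_{T\times T}(X\times X)$ are even, and $P=E_T^0(X)$ has an element of order $p$.

Let $R'=E^0(BT\times BT)=E^0[[x,x']]$. This is a regular local ring, flat over each of its subrings $R_1=E^0[[x]]$ and $R_2=E^0[[x']]$. Identify each $R_i$ with $R$ and put $P_i=R'\otimes_{R_i}P$.

For a finite $(T\times T)$-CW complex $W$, let $\mathcal E(W)$ be the spectrum of $E$-cochains on its Borel construction. The product map
$$\mathcal E(W_1)\otimes_{\mathcal E(*)}\mathcal E(W_2)\to\mathcal E(W_1\times W_2)$$
is an equivalence. To see this, reduce to the case where $W_1$ is an orbit. An orbit is a product of unit circles $S(\lambda)$ of characters, so we reduce further to $W_1=S(\lambda)$. In that case both sides are the cofibre of $e(\lambda)$ on $\mathcal E(W_2)$.

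We obtain a Künneth spectral sequence
$$\operatorname{Tor}^{R'}_s(P_1,P_2)[u^{\pm1}]\Longrightarrow E^*_{T\times T}(X\times X).$$

We claim that it is concentrated in $s\le2$. Let $\kappa$ be the residue field. The sequence $x'$ is regular on $P_1=P[[x']]$, so
$$\operatorname{Tor}^{R_2}_s(P_1,\kappa)=\operatorname{Tor}^{E^0}_s(P,\kappa)=0\quad\text{for }s>2.$$
Apply the local flatness criterion to a second syzygy of $P_1$ over $R'$. It shows that $P_1$ has flat dimension at most $2$ over $R_2$. Since $\operatorname{Tor}^{R'}_s(P_1,P_2)=\operatorname{Tor}^{R_2}_s(P_1,P)$, the claim follows.

The differential $d_2$ vanishes by parity, so the spectral sequence collapses. The abutment is even, so $\operatorname{Tor}_1^{R'}(P_1,P_2)=0$. By the rigidity of Tor over regular local rings [Li],
$$\operatorname{Tor}_s^{R'}(P_1,P_2)=0\quad\text{for all }s>0.\tag{4}$$

Choose an associated prime $\mathfrak q$ of $P$ that contains $p$, and let $c$ be its height. Its two extensions $\mathfrak q_1,\mathfrak q_2\subset R'$ are primes of height $c$, associated to $P_1$ and $P_2$ respectively. Let $\mathfrak Q$ be a prime minimal over $\mathfrak q_1+\mathfrak q_2$. Serre's height inequality [Se, Chapter V] in the regular ring $R'/p$ gives $\operatorname{ht}\mathfrak Q-1\le2(c-1)$. Thus $R'_{\mathfrak Q}$ has global dimension at most $2c-1$.

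On the other hand, by Auslander–Buchsbaum,
$$\operatorname{pd}\,(P_i)_{\mathfrak Q}\ge\operatorname{pd}\,(P_i)_{\mathfrak q_i}=c.$$
By (4), the tensor product of minimal free resolutions of $(P_1)_{\mathfrak Q}$ and $(P_2)_{\mathfrak Q}$ is again a minimal free resolution. Its length is at least $2c$, a contradiction. ∎

## 6. Proof of Theorem B

**Lemma 6.1.** *Let $G$ be a compact Lie group. If $\Phi BP^*(BG)=0$ or $\Phi MU^*(BG)=0$, then $\Phi E_n^*(BG)=0$ for all $n$.*

*Proof.* For a finite complex $Y$, the module $\Phi BP^*(Y)$ is generated in nonnegative degrees. For $\Phi_1$ this is (Q). For $\Phi_2$, apply (Q) to $Y_+\wedge(S^1\cup_pe^2)$ and use the surjections
$$\widetilde{BP}^{\,j+1}\big(Y_+\wedge(S^1\cup_pe^2)\big)\to BP^j(Y)[p]\qquad(j\text{ even}).$$

Since $BP$ is a summand of $MU_{(p)}$, either hypothesis and Lemma 2.1 show that $\{\Phi BP^*(X_k)\}$ is pro-zero in each degree. Fix $k$. As $BP^j(X_k)=0$ for $j>k$, there is a single $l$ for which
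$$\Phi BP^*(X_l)\to\Phi BP^*(X_k)$$
vanishes in all nonnegative degrees. By the first paragraph it vanishes in all degrees.

Tensoring with $E_n^*$ shows that $\{\Phi E_n^*(X_k)\}$ is pro-zero. Its limit is $\Phi E_n^*(BG)$. ∎

*Proof of Theorem B.* Let $C=C_G(A)$. By Theorem A, $\Phi_2E_2^*(BC)\ne0$. Theorem 4.1 gives $\Phi_2E_n^*(BG)\ne0$ for $n\ge r+2$. Part 1 now follows from Lemma 6.1, and part 2 from (HS).

By Proposition 5.1, $E_2^{\rm odd}(BC\times BC)\ne0$. The diagonal copy of $A$ in $G\times G$ is generated by $r$ elements and has centralizer $C\times C$. Theorem 4.1 and Lemma 6.1, applied to $\Phi_1$, give part 3. ∎

## 7. Proof of Corollary C

Let $1\to U(1)\to\tilde C\to C\to1$ be a central extension of compact Lie groups. Let $\alpha\in H^3(BC;\mathbb Z)$ be the transgression of the generator of $H^2(BU(1);\mathbb Z)$. The Serre spectral sequence gives an exact sequence
$$\operatorname{Hom}(\tilde C,U(1))\to\operatorname{Hom}(U(1),U(1))\to H^3(BC;\mathbb Z).$$
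Therefore the following are equivalent:

- $j\alpha=0$;
- the character $z\mapsto z^j$ extends to $\tilde C$;
- that character is trivial on $U(1)\cap\overline{[\tilde C,\tilde C]}$.

Applying this also to the preimages of abelian subgroups, we obtain a standard criterion.

**(∗)** Let $z$ be a central element of order $p$ in a finite group $\tilde P$. Suppose that $z\in[\tilde P,\tilde P]$, and that no nontrivial power of $z$ is a single commutator. Then $B_0(\tilde P/\langle z\rangle)$ has an element of order $p$.

**(a) Order 64.** It is known that $B_0(C_8\rtimes Q_8)\ne0$ [CHKK, ASSU]. Here is a direct check. Let $Q_8=\langle a,b\rangle$ act on $\langle c\rangle\times\langle z\rangle\cong C_8\times C_2$ by the commuting involutions
$$aca^{-1}=c^3,\qquad bcb^{-1}=c^5z,$$
both fixing $z$. Let $\tilde P$ be the semidirect product, so that $\tilde P/\langle z\rangle=C_8\rtimes Q_8$. Since $[a,c]=c^2$ and $[b,c]=c^4z$, we have $z\in[\tilde P,\tilde P]$.

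Suppose $z=[g,h]$. The images of $g$ and $h$ in $Q_8$ commute, so they lie in $\langle q\rangle$ for some $q\in\{a,b,ab\}$. The commutator subgroup of $\langle c,z,q\rangle$ is generated by $c^2$, $c^4z$ or $c^6z$ respectively. None of these cyclic groups contains $z$. So (∗) applies, and we use Theorem B with $A=1$.

**(b) Order $p^5$.** For every odd $p$ there is a group of order $p^5$ with $B_0\ne0$ [HKK]. Again take $A=1$.

**(c) Projective unitary groups.** Write $N=p^3t$ and choose $s$ with $p^{s-1}>t$. Let $D$ be the character group of $\hat A=(\mathbb Z/p^s)^3$, written additively, and let $S=D[p]\cong(\mathbb Z/p)^3$.

Choose $w\in D/S$ of order $p^{s-1}$, and let $\Xi\subset D$ be the preimage of $\{0,w,\dots,(t-1)w\}$. Then $|\Xi|=N$, and the translations that preserve $\Xi$ are exactly those in $S$. Let $A\subset PU(N)$ be the image of $\hat A$ under the representation $\bigoplus_{\xi\in\Xi}\mathbb C_\xi$.

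An element $g\in U(N)$ centralizes $A$ modulo scalars exactly when there is $\lambda\in D$ with $g\mathbb C_\xi=\mathbb C_{\xi+\lambda}$ for all $\xi\in\Xi$. Hence
$$C=C_{PU(N)}(A)=\tilde C/U(1),\qquad \tilde C=U(1)^\Xi\rtimes S.$$

Let $\alpha\in H^3(BC;\mathbb Z)$ be the class of this extension. A character of $U(1)^\Xi$ extends to $\tilde C$ exactly when its exponents are constant on the $S$-orbits. These orbits have $p^3$ elements. So $z\mapsto z^j$ extends from the scalars to $\tilde C$ exactly when $p^3\mid j$, and $\alpha$ has order $p^3$.

Now let $g,h\in\tilde C$ have scalar commutator. The matrices $g^p$ and $h^p$ are diagonal, so
$$[g,h]^{p^2}=[g^p,h^p]=1.$$
Thus $p^2\alpha$ vanishes on every closed abelian subgroup of $C$. It is an element of order $p$ in $B_0(C)$, and Theorem B applies with $r=3$.

**(d) General linear groups.** We realize a group of the type found by Saltman [Sal] as a retract of a centralizer. Let $V=\mathbb F_p^4$, with basis $e_1,\dots,e_4$. Make $\tilde J=V\oplus\Lambda^2V$ a nilpotent algebra by setting $e_ie_j=e_i\wedge e_j$ for $i<j$, with all other products of basis elements zero.

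The commutators in the group $1+\tilde J$ are the elements $1+v\wedge v'$. No nonzero multiple of $\omega=e_1\wedge e_2+e_3\wedge e_4$ is decomposable. Put $J=\tilde J/\mathbb F_p\omega$. By (∗), $B_0(1+J)$ has an element of order $p$.

The algebra $\mathcal A=\mathbb F_p\oplus J$ has dimension $10$ and is generated by $e_1,\dots,e_4$. Put $e_0=1$. On $\mathbb F_p^N=\mathcal A\oplus\mathcal A\oplus\mathbb F_p^{N-20}$ define
$$t_i(a,b,c)=(be_i,0,0),\qquad 0\le i\le4.$$
Since $t_it_j=0$, the five elements $1+t_i$ generate an elementary abelian subgroup $A\subset GL_N(\mathbb F_p)$. Let $C$ be its centralizer.

An element of $C$ preserves $\operatorname{im}t_0=\mathcal A$, and commutes there with right multiplication by each $e_i$. It therefore acts on $\mathcal A$ as left multiplication by a unit. This gives a homomorphism
$$C\to\mathcal A^\times=\mathbb F_p^\times\times(1+J),$$
which is split by letting units act on both copies of $\mathcal A$. So $1+J$ is a retract of $C$, and $B_0(1+J)$ injects into $B_0(C)$. Theorem B applies with $r=5$. ∎

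## 8. Proof of Theorem D

Write $E=E_2$ and $\mathfrak m=(p,u_1)$. For a finite group $H$, put $\mathcal M_H=F(BH_+,E)$. This is a perfect $E$-module, and $\mathcal M_{H\times H'}\simeq\mathcal M_H\otimes_E\mathcal M_{H'}$ [HS, §8].

We split off a summand with finite homotopy groups, using J. Smith's idempotents [Ra, Appendix C] in the manner of Kuhn and Lloyd [KuL].

**Step 1: $E^*(BG)$ is even and locally free away from $\mathfrak m$.** Let $\rho$ be the number of conjugacy classes of commuting pairs of $p$-elements of $G$. By [HKR, Theorem C], $p^{-1}E^*(BG)$ is even and projective of rank $\rho$.

The only remaining prime other than $\mathfrak m$ is $(p)$. By [St], there is an algebra $C_1$ over $\pi_0L_{K(1)}E$, flat over $E^0$ and with $C_1/p\ne0$, such that
$$C_1\otimes_{E^0}E^*(BG)\cong\prod_{[g]}C_1\otimes_{\pi_0L_{K(1)}E}(L_{K(1)}E)^*(BC_G(g)).$$
The product runs over conjugacy classes of $p$-elements. The right side is even and free, because $K(1)^*(BH)$ is even for every finite group $H$. By faithfully flat descent, the localization of $E^*(BG)$ at the prime $(p)\subset E^0$ is even and free.

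**Step 2: a summand of finite length.** By [HKR, Theorem B], the Euler characteristic of $V=K(2)^*(BG)$ is $\rho$. Since $V^{\rm odd}\ne0$, the dimension of $V^{\rm even}$ is at least $m=\rho+1$.

Consider the partition
$$\big((p-1)m,\ (p-1)(m-1),\ \dots,\ p-1\big)$$
of $k=(p-1)m(m+1)/2$. Its hook lengths are prime to $p$, so its Young idempotent $\varepsilon$ lies in $\mathbb Z_{(p)}[\Sigma_k]$. The partition has $m$ rows. Hence, for an even free module $W$ over a nonzero commutative $\mathbb Z_{(p)}$-algebra, $\varepsilon W^{\otimes k}\ne0$ exactly when $W$ has rank at least $m$.

Let $\Gamma=G^k$ and let $\mathcal Q=\varepsilon\mathcal M_G^{\otimes k}$, a retract of $\mathcal M_\Gamma$. By Step 1, $\pi_*\mathcal Q$ vanishes at every prime other than $\mathfrak m$. So it has finite length in each degree.

To see that $\mathcal Q\ne0$, recall that $E/\mathfrak m$ is a finite wedge of suspensions of $K(2)$. It is therefore enough to show that $\varepsilon$ acts nontrivially on $K(2)^*(B\Gamma)=V^{\otimes k}$.

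For odd $p$, it acts nontrivially on $(V^{\rm even})^{\otimes k}$. For $p=2$, an adjacent transposition acts by
$$a\otimes b\mapsto b\otimes a+v_2\,Q_1b\otimes Q_1a,$$
where $Q_1^2=0$ [Wü]. Filter $V$ by $0\subset\ker Q_1\subset V$. On the associated graded of $V^{\otimes k}$ the action is the ordinary permutation action, so $\varepsilon$ is again nonzero.

If $\pi_{\rm odd}\mathcal Q=0$, put $P=\pi_0\mathcal Q$. Since $E^0$ has global dimension $2$, the Künneth spectral sequence gives
$$\pi_1(\mathcal Q\otimes_E\mathcal Q)\cong\operatorname{Tor}_1^{E^0}(P,P).$$
The module $P$ contains a copy of the residue field $\kappa$, so $\operatorname{Tor}_2(P,P)\supset\operatorname{Tor}_2(\kappa,\kappa)\ne0$. By rigidity, $\operatorname{Tor}_1(P,P)\ne0$. After replacing $(\Gamma,\mathcal Q)$ by $(\Gamma^2,\mathcal Q\otimes_E\mathcal Q)$ if necessary, we may assume that $\pi_{\rm odd}\mathcal Q\ne0$.

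**Step 3: the norm.** Consider the cofibre sequence
$$E\wedge B\Gamma_+\xrightarrow{\rm Nm}\mathcal M_\Gamma\to E^{t\Gamma}.$$
By Greenlees–Sadofsky [GS], $E^{t\Gamma}/(p,u_1)=(E/\mathfrak m)^{t\Gamma}=0$. The elements $p$ and $u_1$ act nilpotently on $\mathcal Q$, because $\mathcal Q$ is perfect and supported at $\mathfrak m$. They therefore act nilpotently on $F_E(\mathcal Q,E^{t\Gamma})$, which also vanishes modulo $(p,u_1)$. So $F_E(\mathcal Q,E^{t\Gamma})=0$.

It follows that $\pi_*\mathcal Q$ lies in the image of the norm. In particular, the norm is nonzero in odd degrees. It is $E_*$-linear and natural, and
$$E_*(B\Gamma)=E_*\otimes_{MU_*}MU_*(B\Gamma).$$
Hence the norm $MU_j(B\Gamma)\to MU^{-j}(B\Gamma)$ is nonzero for some odd $j$.

The group $MU_j(B\Gamma)$ is the bordism group of free unitary $\Gamma$-manifolds. By the Pontryagin–Thom construction [tD], the norm factors as
$$MU_j(B\Gamma)\to\Omega_j^{U,\Gamma}\to MU_j^\Gamma\to MU^{-j}(B\Gamma).$$
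So the first map is nonzero, which proves the first assertion of Theorem D. The second follows from Corollary C(a) and (b). ∎

**Remaining questions.** We do not know whether $BP^{\rm odd}(BPU(N))$ can be nonzero without passing to the square. We also do not know whether the Kono–Yagita conjecture holds for simply connected groups.
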